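\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kr}{\mathfrak{r}}
\newcommand{\kF}{\mathfrak{F}}
\newcommand{\kE}{\mathfrak{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
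\newcommand{\pp}{\pi\times\widetilde{\pi}}
\renewcommand{\epsilon}{\varepsilon}

\title[Landau--Siegel zeroes and the Hoheisel phenomenon]{Landau--Siegel zeroes and the $\mathrm{GL}_n$ Hoheisel phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There are $\gg Q^{n+1}$ cuspidal automorphic representations $\pi$ of $\GL_n$ over a given number field with analytic conductor at most $Q$. We prove that for all but $O_\epsilon(Q^{n+1/2+\epsilon})$ of them, $L(s,\pp)$ has no Landau--Siegel zero, its short interval prime number theorem has no exceptional term, and $L(1,\pi,\mathrm{Ad})\gg 1/\log\log Q$. The last bound is the one supplied by the generalized Riemann hypothesis. We use no unproved case of functoriality or of the Ramanujan conjecture. The proof rests on a result valid for every $\pi$: a zero very close to $s=1$ forces the Hecke eigenvalues to be small on average at primes far below the conductor.
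\end{abstract}

\maketitle

\section{Introduction}

A real zero of a Dirichlet $L$-function close to $s=1$ has two familiar effects. It makes $L(1,\chi)$ small, and it puts a second main term into the prime number theorem for arithmetic progressions. Under the generalized Riemann hypothesis (GRH) there is no such zero, and Littlewood \cite{Littlewood} deduced that $L(1,\chi)\gg1/\log\log q$ for real $\chi \pmod q$.

The same difficulty arises on $\GL_n$. Let $F$ be a number field with ring of ad\`eles $\A$. Let $\kF_n$ be the set of unitary cuspidal automorphic representations $\pi$ of $\GL_n(\A)$ whose central character is trivial on the diagonally embedded positive reals. Write $C(\pi)$ for the analytic conductor, and put
\[
\kappa(\pi)=\mathop{\mathrm{Res}}_{s=1}L(s,\pp),\qquad -\frac{L'}{L}(s,\pp)=\sum_{\kn}\frac{\Lambda_{\pp}(\kn)}{\N\kn^s}.
\]
Thus $\kappa(\pi)$ is $L(1,\pi,\mathrm{Ad})$ times a constant depending on $F$.

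Humphries and Thorner \cite[Theorem 2.1]{HT} proved that $L(s,\pp)$ has at most one zero $\beta_1$, necessarily real, in a region
\begin{equation}\label{eqn:ZFR}
\re(s)\geq1-\frac{c}{\log(C(\pi)(|\im(s)|+e))}.
\end{equation}
They also extended the theorems of Hoheisel and Linnik as follows. If $A$ and $C(\pi)$ are sufficiently large, $x\geq C(\pi)^{c'A^2}$, and $x^{1-c''/A}\leq h\leq x$, then
\begin{equation}\label{eqn:HT}
\sum_{x<\N\kn\leq x+h}\Lambda_{\pp}(\kn)=h(1-\xi^{\beta_1-1})(1+O(e^{-c'''A}))
\end{equation}
for some $\xi\in[x,x+h]$. The constants are positive and depend only on $n$ and $F$, and $\xi^{\beta_1-1}$ is omitted when $\beta_1$ does not exist. Their bound on $\beta_1$ allows the main term to be smaller than $h$ by a power of $C(\pi)$.

The zero $\beta_1$ and the size of $\kappa(\pi)$ are well understood only in low rank. For $n=2$, see the work of Hoffstein and Lockhart and its appendix by Goldfeld, Hoffstein, and Lieman \cite{HL}. Some functorial lifts from $\GL_2$ are treated by Ramakrishnan and Wang \cite{RW}. For Dirichlet $L$-functions, a zero-free half-plane has recently been obtained \cite{OpenAI}. In arbitrary rank, Hoffstein and Ramakrishnan \cite{HR} showed how to approach exceptional zeroes assuming functoriality. Without that assumption, one has Brumley's bound $\kappa(\pi)\gg C(\pi)^{-O(1)}$ \cite{Brumley}. Thorner \cite{Thorner} has proved Siegel-type bounds for $L(s,\pi\times\pi')$, but with $\pi'$ fixed, so they do not reach $L(s,\pp)$.

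One usually shows that exceptional zeroes are rare by means of a zero density estimate. Such estimates are known for $L(s,\pi\times\pi')$ when $\pi$ varies and $\pi'$ is fixed \cite{BTZ,HT2}. To our knowledge there is none for the family $L(s,\pp)$ when $n\geq3$. Zero detection takes place at primes larger than the conductor, and a large sieve of that length would call for the $L$-functions of $\pi\times\widetilde\pi\times\pi'\times\widetilde\pi'$. The Kuznetsov formula does give mean values of $1/\kappa(\pi)$ (see \cite[Section 1.6]{JN}). By Markov's inequality, these bound the proportion of $\pi$ with $\kappa(\pi)<\eta$ by about $\eta$, which saves nothing polynomial when $\eta$ has logarithmic size. Here, we get around this obstacle by detecting $\beta_1$ at small primes.

\section{Main results}

Throughout, $n\geq2$ and $F$ are fixed, and all constants may depend on them. Put $\kF_n(Q)=\{\pi\in\kF_n\colon C(\pi)\leq Q\}$. Brumley and Mili\'cevi\'c \cite[Theorem 1.1]{BM} have shown that $|\kF_n(Q)|\gg Q^{n+1}$ for large $Q$.

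\begin{theorem}\label{thm:main}
Let $\epsilon>0$. There exist positive constants $c_1,\ldots,c_6$, depending only on $n$, $F$, and $\epsilon$, with the following property. For each $Q\geq16$, there is a set $\kE(Q)\subseteq\kF_n(Q)$ satisfying
\begin{equation}\label{eqn:exceptional}
|\kE(Q)|+\sum_{\pi\in\kE(Q)}\frac{1}{\kappa(\pi)}\ll_\epsilon Q^{n+\frac12+\epsilon}
\end{equation}
such that the following hold for every $\pi\in\kF_n(Q)\setminus\kE(Q)$.
\begin{enumerate}
\item The function $L(s,\pp)$ has no zero at all in the region
\[
\re(s)\geq1-\frac{c_1}{\log(C(\pi)(|\im(s)|+e))}.
\]
\item We have $\kappa(\pi)\geq c_2/\log\log Q$.
\item If $A\geq c_3$, $x\geq Q^{c_4A^2}$, and $x^{1-c_5/A}\leq h\leq x$, then
\[
\sum_{x<\N\kn\leq x+h}\Lambda_{\pp}(\kn)=h(1+O_\epsilon(e^{-c_6A})).
\]
\end{enumerate}
\end{theorem}

The bound in (2) is the one that Littlewood's argument gives under GRH and the Ramanujan conjecture. By \eqref{eqn:exceptional}, the exceptions are negligible both in natural density and with the weights that occur in the Kuznetsov formula.

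\begin{remark}
Theorem \ref{thm:main} falls short of the two problems that \eqref{eqn:HT} leaves open. We do not eliminate $\beta_1$ for every $\pi$. Nor do we obtain an error term tending to zero when $h=x^{1-\delta}$ with $\delta$ fixed, which would call for a zero-free region wider than \eqref{eqn:ZFR}.
\end{remark}

The main input is a statement about a single representation. Let $\lambda_{\pp}(\kn)$ be the Dirichlet coefficients of $L(s,\pp)$, and define
\[
\theta_\pi(z)=\min\Big\{1,\sum_{z<\N\kp\leq z^2}\frac{\lambda_{\pp}(\kp)}{\N\kp}\Big\}.
\]
At unramified primes we have $\lambda_{\pp}(\kp)=|\lambda_\pi(\kp)|^2$, so one expects $\theta_\pi(z)$ to be close to $\log2$.

\begin{theorem}\label{thm:small}
There exists a constant $c_7>0$ with the following property. Let $\pi\in\kF_n(Q)$ and $3\leq z\leq Q$, and put $u=(\log Q)/\log z$. Then
\[
\kappa(\pi)\geq\Big(\frac{\theta_\pi(z)}{2u}\Big)^{c_7u}\frac{L(1+1/\log Q,\pp)}{\log Q},
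\]
and every real zero $\beta<1$ of $L(s,\pp)$ satisfies
\[
(1-\beta)\log Q\geq\Big(\frac{\theta_\pi(z)}{2u}\Big)^{c_7u}.
\]
\end{theorem}

In particular, the Siegel-type bounds for $\kappa(\pi)$ and $\beta_1$ can fail only if the Hecke eigenvalues are small, by a power, at every scale down to a power of $\log C(\pi)$.

\begin{corollary}\label{cor:lacunary}
Let $\epsilon>0$ and $\delta=\epsilon/(4c_7)$. Suppose that $C(\pi)$ is sufficiently large in terms of $\epsilon$, and that either $\kappa(\pi)\leq C(\pi)^{-\epsilon}$ or $\beta_1\geq1-C(\pi)^{-\epsilon}$. Then
\[
\sum_{z<\N\kp\leq z^2}\frac{\lambda_{\pp}(\kp)}{\N\kp}\leq z^{-\delta}\qquad\text{whenever}\qquad \max\{3,(2\log C(\pi))^{1/\delta}\}\leq z\leq C(\pi).
\]
\end{corollary}

The idea of multiplying small primes together to reach a range where an asymptotic formula holds goes back to work of Vinogradov and Linnik on quadratic nonresidues. For real Dirichlet characters with an exceptional zero, results of the same kind as Corollary \ref{cor:lacunary} are due to Heath-Brown \cite{HB} and to Tao and Ter\"av\"ainen \cite{TT}.

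To deduce Theorem \ref{thm:main}, we prove a short large sieve inequality for the adjoint coefficients. It follows the Poincar\'e series method used over $\Q$ by Blomer \cite{Blomer}, Jana and Nelson \cite{JN}, and Jana \cite{Jana}. The analytic newvectors of \cite{JN} are constructed at real places. We give a short proof of the version that we need, valid also at complex places.

\section{Properties of $L$-functions}

We collect the facts that we use; see \cite[Section 3]{HT} for further references. The letters $A_1,A_2,\ldots$ denote sufficiently large constants.

\subsection{Standard $L$-functions}

Let $\pi\in\kF_n$ have conductor $\kq_\pi$, Satake parameters $\alpha_{j,\pi}(\kp)$, and archimedean parameters $\mu_{j,\pi}(v)$. With $d(v)=[F_v:\R]$, we have
\[
C(\pi)=D_F^n\,\N\kq_\pi\prod_{v\mid\infty}C(\pi_v),\qquad C(\pi_v)=\prod_{j=1}^n(e+|\mu_{j,\pi}(v)|^{d(v)}).
\]
The bounds of Luo--Rudnick--Sarnak and M\"uller--Speh give
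\begin{equation}\label{eqn:LRS}
|\alpha_{j,\pi}(\kp)|\leq\N\kp^{\frac12-\frac{1}{n^2+1}},\qquad\re(\mu_{j,\pi}(v))\geq-\frac12+\frac{1}{n^2+1}.
\end{equation}
If $\kp\nmid\kq_\pi$, then the $\alpha_{j,\pi}(\kp)^{-1}$ are a permutation of the $\overline{\alpha_{j,\pi}(\kp)}$.

\subsection{Rankin--Selberg $L$-functions}

The numbers $\Lambda_{\pp}(\kn)$ are nonnegative \cite[Lemma a]{HR}, and hence so are the numbers $\lambda_{\pp}(\kn)$. The function $L(s,\pp)$ is holomorphic apart from a simple pole at $s=1$, and it satisfies
\begin{equation}\label{eqn:convex}
|(s-1)L(s,\pp)|\leq(C(\pi)(|\im(s)|+e))^{A_1},\qquad\tfrac12\leq\re(s)\leq3.
\end{equation}
By work of Brumley \cite[Theorem 3]{Brumley} and Li \cite[Theorem 2]{Li} (see \cite[Section 4]{HT} for number fields), we have
\begin{equation}\label{eqn:kappa}
C(\pi)^{-A_2}\leq\kappa(\pi)\ll_\epsilon C(\pi)^\epsilon.
\end{equation}

The conductor of $L(s,\pp)$ is at most $C(\pi)^{O(1)}$, and its gamma factors have no poles in $\re(s)>1-2/(n^2+1)$. The Hadamard factorization and Stirling's formula therefore give
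\begin{equation}\label{eqn:Hadamard}
\frac{d}{d\sigma}\log\big((\sigma-1)L(\sigma,\pp)\big)=\sum_\rho\re\Big(\frac{1}{\sigma-\rho}\Big)+O(\log C(\pi)),\qquad1<\sigma\leq2.
\end{equation}
Here $\rho$ runs over the zeroes of the completed $L$-function, and every term of the sum is nonnegative.

\section{Small primes and the residue}

In this section we fix $\pi\in\kF_n(Q)$ and write
\[
a(\kn)=\lambda_{\pp}(\kn),\qquad\kappa=\kappa(\pi),\qquad\cL=\log Q,\qquad\sigma_0=1+\cL^{-1},\qquad\cM=L(\sigma_0,\pp).
\]
Note that $\cM\geq1$. Discarding the zeroes in \eqref{eqn:Hadamard}, we find that
\begin{equation}\label{eqn:mertens}
\sum_\kn\frac{\Lambda_{\pp}(\kn)}{\N\kn^{\sigma_0}}\leq A_3\cL.
\end{equation}

\begin{lemma}\label{lem:zero}
If $\beta<1$ and $L(\beta,\pp)=0$, then $1-\beta\gg\kappa/\cM$.
\end{lemma}

\begin{proof}
Suppose first that $\beta$ is a zero of the completed $L$-function. Keep only that zero in \eqref{eqn:Hadamard} and integrate over $1<\sigma\leq\sigma_0$. This gives
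\[
\log\frac{\cM}{\cL\kappa}\geq\log\Big(1+\frac{1}{(1-\beta)\cL}\Big)-O(1),
\]
which implies the claim. Otherwise, $1-\beta\geq2/(n^2+1)$. Discarding all of the zeroes in \eqref{eqn:Hadamard} then gives $\kappa/\cM\ll1/\cL\ll1-\beta$.
\end{proof}

\begin{lemma}\label{lem:count}
There is a constant $A_4$ such that if $X=Q^{A_4}$ and $Y\geq2X$, then
\[
\sum_{X\leq\N\kn\leq Y/2}\frac{a(\kn)}{\N\kn}\ll\kappa\log Y.
\]
\end{lemma}

\begin{proof}
By Mellin inversion,
\[
\sum_\kn\frac{a(\kn)}{\N\kn}\big(e^{-\N\kn/Y}-e^{-\N\kn/X}\big)=\frac{1}{2\pi i}\int_{\re(s)=1}L(1+s,\pp)\Gamma(s)(Y^s-X^s)\,ds.
\]
Move the contour to $\re(s)=-\frac12$. By \eqref{eqn:convex}, the right side is $\kappa\log(Y/X)+O(Q^{A_1}X^{-1/2})$. By \eqref{eqn:kappa}, the error term is $O(\kappa)$ once $A_4\geq2(A_1+A_2)$. The weight on the left is nonnegative, and it is at least $e^{-1/2}-e^{-1}$ when $X\leq\N\kn\leq Y/2$.
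\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Write $\theta=\theta_\pi(z)$. We bound the sum in Lemma \ref{lem:count} from below using ideals $\kn=\km\kr$, where the prime factors of $\km$ have norm at most $z$ and those of $\kr$ have norm in $(z,z^2]$.

Let $\cM_z=\sum_\km a(\km)\N\km^{-\sigma_0}$, the part of the Euler product for $\cM$ over $\N\kp\leq z$. By \eqref{eqn:mertens},
\[
\log\frac{\cM}{\cM_z}\leq\sum_{\N\kn>z}\frac{\Lambda_{\pp}(\kn)}{\N\kn^{\sigma_0}\log\N\kn}\leq A_3u.
\]
Logarithmic differentiation of the partial Euler product, together with \eqref{eqn:mertens}, gives
\[
\sum_\km\frac{a(\km)\log\N\km}{\N\km^{\sigma_0}}\leq A_3\cL\cM_z.
\]
Hence the ideals with $\N\km>Q^{2A_3}$ contribute at most half of $\cM_z$, and
\begin{equation}\label{eqn:smooth}
\sum_{\N\km\leq Q^{2A_3}}\frac{a(\km)}{\N\km}\geq\frac12e^{-A_3u}\cM.
\end{equation}

Let $k=\lceil A_4u\rceil$, and restrict $\kr$ to have exactly $k$ prime factors, counted with multiplicity. Then $X\leq z^k<\N\kr\leq z^{2k}\leq X^2Q^2$. Since $\Lambda_{\pp}\geq0$, each coefficient of the power series
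\[
\sum_{j\geq0}a(\kp^j)T^j=\exp\Big(\sum_{j\geq1}\frac{\Lambda_{\pp}(\kp^j)}{j\log\N\kp}T^j\Big)
\]
is at least the corresponding coefficient of $\exp(a(\kp)T)$. Multiplying over $z<\N\kp\leq z^2$, we obtain
\begin{equation}\label{eqn:rough}
\sum_\kr\frac{a(\kr)}{\N\kr}\geq\frac{\theta^k}{k!}.
\end{equation}

The products $\km\kr$ are distinct, and $a(\km\kr)=a(\km)a(\kr)$. We multiply \eqref{eqn:smooth} by \eqref{eqn:rough} and apply Lemma \ref{lem:count} with $Y=2X^2Q^{2+2A_3}$. The result is
\[
e^{-A_3u}\,\frac{\theta^k}{k!}\,\cM\ll\kappa\cL.
\]
Since $\theta\leq1\leq u$ and $k\ll u$, the first assertion follows when $c_7$ is large enough. The second then follows from Lemma \ref{lem:zero}, after increasing $c_7$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lacunary}]
Take $Q=C(\pi)$. Under either hypothesis, Theorem \ref{thm:small} gives
\[
\Big(\frac{\theta_\pi(z)}{2u}\Big)^{c_7u}\leq Q^{-\epsilon}\log Q\leq Q^{-\epsilon/2}.
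\]
Since $Q^{1/u}=z$, we obtain $\theta_\pi(z)\leq2uz^{-2\delta}$. Finally, $2u\leq2\log Q\leq z^\delta$.
\end{proof}

\section{A large sieve for the adjoint coefficients}

Let $G=\GL_n$, let $U$ be its upper triangular unipotent subgroup, and let $P$ be the subgroup of matrices with last row $e_n=(0,\ldots,0,1)$. We embed $\GL_{n-1}$ in the upper left corner, and write $U_{n-1}=U\cap\GL_{n-1}$. Fix a nontrivial character $\psi$ of $F\backslash\A$, and put $\psi(w)=\psi(\sum_iw_{i,i+1})$ for $w\in U(\A)$. We give $U(F)\backslash U(\A)$ volume $1$. The absolute values $|\cdot|_v$ are normalized to satisfy the product formula.

\subsection{Archimedean test vectors}

Let $v\mid\infty$, and realize $\pi_v$ in its Whittaker model. We use two known facts. First, the inner product
\[
\langle W,W'\rangle=\int_{U_{n-1}(F_v)\backslash\GL_{n-1}(F_v)}W(h)\overline{W'(h)}\,dh
\]
is $G(F_v)$-invariant \cite{Baruch}. Second, every smooth $\psi$-equivariant function on $\GL_{n-1}(F_v)$ with compact support modulo $U_{n-1}(F_v)$ is the restriction of a smooth vector of $\pi_v$ \cite[Proposition 5]{Jacquet}.

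Fix one such function $\phi_v$ of norm $1$, independently of $\pi$, and let $W_v\in\pi_v$ restrict to $\phi_v$. For $x\in F_v^n$ with $x_n\neq0$, let $r(x)$ be the identity matrix with its last row replaced by $x$.

\begin{lemma}\label{lem:newvector}
There is a constant $\tau\in(0,\frac14)$, independent of $\pi$, such that
\[
\|\pi_v(r(x))W_v-W_v\|\leq\tfrac12\qquad\text{whenever}\qquad\max_j|(x-e_n)_j|_v\leq\tau/C(\pi_v).
\]
\end{lemma}

For real $v$, this is a form of \cite[Theorem 1]{JN}. The use of central elements to control the last row in the Kirillov model also appears in work of Nelson \cite{Nelson}.

\begin{proof}
The complexified Lie algebra of $G(F_v)$ is a sum of $d(v)$ copies of $\mathfrak{gl}_n(\mathbb{C})$. Let $E_{ij}$ be the standard basis of one copy. We will show that
\begin{equation}\label{eqn:derivative}
\|E_{nj}W_v\|\ll C(\pi_v)^{1/d(v)},\qquad1\leq j\leq n.
\end{equation}
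This suffices. Indeed, $r(x)=\exp(Y)$ for a matrix $Y$ supported in the last row, with entries of modulus $O((\tau/C(\pi_v))^{1/d(v)})$, and unitarity gives $\|\pi_v(\exp Y)W_v-W_v\|\leq\|YW_v\|$.

Capelli's theorem \cite{HU} states that the coefficients of the polynomial
\begin{equation}\label{eqn:Capelli}
\sum_{\omega\in S_n}\mathrm{sgn}(\omega)Z_{1,\omega(1)}\cdots Z_{n,\omega(n)},\qquad Z_{ij}=E_{ij}+(T+i-1)\delta_{ij},
\end{equation}
are central in the enveloping algebra. This polynomial acts on $\pi_v$ by
\[
\prod_{j=1}^n\Big(T+\nu_j+\frac{n-1}{2}\Big)=\sum_{k=0}^nb_kT^k,
\]
where $(\nu_j)$ is the infinitesimal character. Now $\pi_v$ is induced from unitary characters and discrete series twisted by powers $|\det|_v^\sigma$ with $|\sigma|<\frac12$. For each inducing block, the associated numbers $1+|\nu_j|$ and $1+|\mu_{j,\pi}(v)|$ are comparable. Hence $b_k\ll C(\pi_v)^{1/d(v)}$. Note also that $b_n=1$.

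Let $\ell(W)=W(1)$. There is a constant $\eta\neq0$ such that $\ell(E_{ik}W)=\eta\delta_{k,i+1}\ell(W)$ for all $i<k$. Suppose that $i<k$ and that $D$ is a polynomial in elements $E_{ab}$ with $a<i$. For $i'\leq i$ we have $[E_{ab},E_{i'k}]=\delta_{bi'}E_{ak}$. Thus $DE_{ik}-E_{ik}D$ lies in the right ideal generated by the $E_{ak}$ with $a<i$. The functional $\ell$ annihilates this ideal, so
\[
\ell(DE_{ik}W)=\eta\delta_{k,i+1}\ell(DW).
\]
Consequently, after applying $\ell$ to \eqref{eqn:Capelli}, we may replace each $Z_{i,i+1}$ by $\eta$ and each $Z_{ik}$ with $k>i+1$ by $0$.

Let $\Delta_m(T)$ be the determinant, with factors ordered by rows, of the upper left $m\times m$ block of the resulting matrix, and put $\Delta_0=1$. It is monic of degree $m$, and its coefficients involve only the $E_{ab}$ with $b\leq a\leq m$. In particular, $\Delta_{j-1}(T)$ commutes with $E_{nj}$. Expanding along the last row, we find that every smooth vector $W$ satisfies
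\[
\sum_{k=0}^nb_kT^k\,\ell(W)=\sum_{j=1}^n(-\eta)^{n-j}\ell(E_{nj}\Delta_{j-1}(T)W)+(T+n-1)\ell(\Delta_{n-1}(T)W).
\]
Compare coefficients of $T^{j-1}$ for $j=n,n-1,\ldots,1$ in turn. By descending induction on $j$, there are elements $D_{jk}$ in the enveloping algebra of $\mathfrak{gl}_{n-1}$, independent of $\pi$, such that
\begin{equation}\label{eqn:linear}
\ell(E_{nj}W)=\sum_{k=0}^nb_k\,\ell(D_{jk}W)\qquad\text{for all }W.
\end{equation}

For $h\in\GL_{n-1}(F_v)$, we have $(E_{nj}W_v)(h)=\ell((\mathrm{Ad}(h)E_{nj})\pi_v(h)W_v)$. Here $\mathrm{Ad}(h)E_{nj}$ is a linear combination of $E_{n1},\ldots,E_{nn}$ with coefficients smooth in $h$. Also, $\ell(D_{jk}\pi_v(h)W_v)$ is a derivative of $\phi_v$ at $h$. By \eqref{eqn:linear}, the restriction of $E_{nj}W_v$ to $\GL_{n-1}(F_v)$ is therefore $\sum_kb_k\phi_{jk}$, where the $\phi_{jk}$ are independent of $\pi$. These functions are $\psi$-equivariant, smooth, and supported in the support of $\phi_v$. (For equivariance, one may define them on a smooth section for $U_{n-1}(F_v)$ and extend.) This proves \eqref{eqn:derivative}.
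\end{proof}

\subsection{Poincar\'e series}

Let $\kq$ be a nonzero integral ideal, and let $X=(X_v)_{v\mid\infty}$ with each $X_v\geq1$. Put
\[
\kF(\kq,X)=\{\pi\in\kF_n\colon\kq_\pi=\kq,\ C(\pi_v)\leq X_v\text{ for all }v\mid\infty\},\qquad R=\N\kq\prod_{v\mid\infty}X_v.
\]
By a \emph{weight} we mean a family $\ba=(\ba_\kp)_{\kp\nmid\kq}$ of integer vectors, almost all zero, with $a_{\kp,1}\geq\cdots\geq a_{\kp,n}$ and $\sum_ja_{\kp,j}=0$. We define
\[
H(\ba)=\prod_\kp\N\kp^{\max_j|a_{\kp,j}|},\qquad s_\ba(\pi)=\prod_\kp s_{\ba_\kp}(\alpha_{1,\pi}(\kp),\ldots,\alpha_{n,\pi}(\kp)),
\]
where $s_{\ba_\kp}$ is the character of $\GL_n(\mathbb{C})$ with highest weight $\ba_\kp$.

\begin{proposition}\label{prop:sieve}
There is a constant $c_8>0$ such that if $L\leq c_8R^{1/2}$, then for all complex numbers $c(\ba)$ and all $\epsilon>0$,
\[
\sum_{\pi\in\kF(\kq,X)}\frac{1}{\kappa(\pi)}\Big|\sum_{H(\ba)\leq L}c(\ba)s_\ba(\pi)\Big|^2\ll_\epsilon R^{n+\epsilon}\sum_{H(\ba)\leq L}|c(\ba)|^2.
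\]
\end{proposition}

\begin{proof}
Write $f(\pi)$ for the inner sum on the left and $\|c\|^2$ for the sum on the right. Let $K=\prod_\kp G(\mathcal{O}_\kp)$, with volume $1$. Let $K_1(\kq)\subseteq K$ be the subgroup whose last row is congruent to $e_n$ modulo $\kq$; its index is at most $\N\kq^n$. Fix a diagonal $t\in G(\A_{\mathrm{fin}})$ with $t_{nn}=1$ such that $w\mapsto\psi(twt^{-1})$ is unramified at every finite place. Write $\varpi^\ba$ for the diagonal element with valuations $\ba$, and $\delta_B$ for the modulus character of the Borel subgroup.

\medskip\noindent\emph{Step 1: the cusp forms.}
For $\pi\in\kF(\kq,X)$, let $\varphi_\pi\in\pi$ have Whittaker function $W=W_{\mathrm{fin}}\prod_{v\mid\infty}W_v$. Here $W_v$ is as in Lemma \ref{lem:newvector}, and $W_{\mathrm{fin}}$ is the $K_1(\kq)$-invariant newvector \cite{JPSS}, normalized by $W_{\mathrm{fin}}(t)=1$. Shintani's formula \cite{Shintani} gives
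\[
W_{\mathrm{fin}}(t\varpi^\ba)=\delta_B(\varpi^\ba)^{1/2}s_\ba(\pi).
\]
Let $S$ consist of the archimedean places and the primes dividing $\kq$. Taking the residue of the Rankin--Selberg integral (see \cite[Section 4]{LM}) gives
\[
\|\varphi_\pi\|^2\asymp\mathop{\mathrm{Res}}_{s=1}L^S(s,\pp)\prod_{v\in S}\|W_v\|^2,
\]
where the local norms are integrals over $U\backslash P$. The residue is at most $\kappa(\pi)$, since each omitted Euler factor is at least $1$. The archimedean norms equal $1$. For $\kp\mid\kq$, the formula for the newvector in \cite{Matringe}, Cauchy's identity, and \eqref{eqn:LRS} give
\[
\|W_\kp\|^2\asymp\prod_{i,j}\Big(1-\frac{\alpha_{i,\pi}(\kp)\overline{\alpha_{j,\pi}(\kp)}}{\N\kp}\Big)^{-1}\ll1.
\]
Therefore
\begin{equation}\label{eqn:norm}
\|\varphi_\pi\|^2\ll_\epsilon\kappa(\pi)\N\kq^\epsilon.
\end{equation}

\medskip\noindent\emph{Step 2: the test function.}
For $v\mid\infty$, let $B_v=\{x\in F_v^n\colon\max_j|(x-e_n)_j|_v\leq\tau/X_v\}$. Define
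\begin{align*}
\Phi_v(w\,h\,r(x))&=\psi(w)\phi_v(h)|\det h|_v&&(w\in U(F_v),\ h\in\GL_{n-1}(F_v),\ x\in B_v),\\
\Phi_{\mathrm{fin}}(w\,t\varpi^\ba k)&=\psi(w)\delta_B(\varpi^\ba)^{1/2}\,\overline{c(\ba)}&&(w\in U(\A_{\mathrm{fin}}),\ H(\ba)\leq L,\ k\in K_1(\kq)),
\end{align*}
and let these functions vanish elsewhere. The second is well defined because $\ba$ is dominant. Put $\Phi=\Phi_{\mathrm{fin}}\prod_v\Phi_v$.

In these coordinates, the measure on $U(F_v)\backslash G(F_v)$ is $|\det h|_v^{-1}dh\,d\mu(x)$, where $\mu$ is comparable to Lebesgue measure near $e_n$. Hence
\[
\int W_v\overline{\Phi_v}=\int_{B_v}\langle\pi_v(r(x))W_v,W_v\rangle\,d\mu(x),
\]
which has real part at least $\mu(B_v)/2$ by Lemma \ref{lem:newvector}. Set $V=[K:K_1(\kq)]^{-1}\prod_v\mu(B_v)$, so that $V\gg R^{-n}$. We obtain
\begin{equation}\label{eqn:local}
\Big|\int_{U(\A)\backslash G(\A)}W\overline\Phi\Big|\gg V|f(\pi)|,\qquad\int_{U(\A)\backslash G(\A)}|\Phi|^2\ll V\|c\|^2.
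\end{equation}

\medskip\noindent\emph{Step 3: orthogonality.}
The function $\Phi$ has compact support modulo $U(F)$, so the sum $\cP(g)=\sum_{\gamma\in U(F)\backslash G(F)}\Phi(\gamma g)$ is locally finite. We claim that
\begin{equation}\label{eqn:orth}
\int_{G(F)\backslash G(\A)}|\cP|^2=\int_{U(\A)\backslash G(\A)}|\Phi|^2.
\end{equation}
By unfolding, the left side is the integral of $\sum_\gamma\Phi(\gamma g)\overline{\Phi(g)}$ over $U(F)\backslash G(\A)$. We may suppose that the unipotent component $w$ of $g$ lies in a fixed compact set.

Suppose that $\Phi(\gamma g)\Phi(g)\neq0$. Use unprimed coordinates for $g$ and primed coordinates for $\gamma g$. We estimate the entries $y_j$ of $y=e_n\gamma-e_n\in F^n$ at each place, using $e_n\gamma=e_n(\gamma g)g^{-1}$.

At $v\mid\infty$, we may take $h$ in a fixed compact set, and
\[
y=(x'-x)r(x)^{-1}h^{-1}w^{-1}.
\]
Thus $|y_j|_v\ll1/X_v$. At a finite place,
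\[
e_n\gamma=\varpi_\kp^{a'_{\kp,n}}\,e_nk'k^{-1}\varpi^{-\ba}t^{-1}w^{-1}.
\]
If $\kp\mid\kq$, then both weights vanish at $\kp$ and $e_nk'k^{-1}\equiv e_n\pmod\kq$, so $|y_j|_\kp\leq C_\kp|\kq|_\kp$. If $\kp\nmid\kq$, then
\[
|y_j|_\kp\leq C_\kp\,\N\kp^{\max_i|a_{\kp,i}|+\max_i|a'_{\kp,i}|}.
\]
The constants $C_\kp$ are fixed, and they equal $1$ for almost all $\kp$. Hence $\prod_v|y_j|_v\ll L^2/R$. If $c_8$ is small enough, the product formula forces $y=0$, so that $\gamma\in P(F)$.

To prove \eqref{eqn:orth}, it remains to check that
\[
\int_{U(F)\backslash U(\A)}\ \sum_{\gamma\in U(F)\backslash P(F)}\Phi(\gamma wg)\overline{\psi(w)}\,dw=\Phi(g).
\]
We may take $\gamma\in U_{n-1}(F)\backslash\GL_{n-1}(F)$. Integration over the last column of $w$ annihilates each term except those for which the last row of $\gamma\in\GL_{n-1}(F)$ is $(0,\ldots,0,1)$. Repeating this with the remaining columns leaves only $\gamma=1$.

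\medskip\noindent\emph{Step 4: Bessel's inequality.}
Let $\cP_0$ be the integral of $\cP$ over the diagonally embedded positive reals. Since $|\det g|_\A\asymp1$ on the support of $\cP$, the Cauchy--Schwarz inequality, \eqref{eqn:orth}, and \eqref{eqn:local} give $\|\cP_0\|^2\ll V\|c\|^2$. Unfolding gives $\langle\varphi_\pi,\cP_0\rangle=\int W\overline\Phi$. The forms $\varphi_\pi$ are mutually orthogonal, so
\[
V^2\sum_{\pi\in\kF(\kq,X)}\frac{|f(\pi)|^2}{\|\varphi_\pi\|^2}\ll V\|c\|^2.
\]
The proposition follows from \eqref{eqn:norm} and the bound $V\gg R^{-n}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We may assume that $\epsilon\leq1$, and we put $\delta=\epsilon/10$. Constants may now depend on $\epsilon$. We may also assume that $Q$ is large, since for bounded $Q$ we can take $\kE(Q)=\kF_n(Q)$.

\subsection{The exceptional set}

Every $\pi\in\kF_n(Q)$ lies in a family $\kF(\kq,X)$ for which $\N\kq\leq Q$, each $X_v$ is a power of $2$, and $Q\leq R\leq2^{[F:\Q]}Q$. To see this, round each $C(\pi_v)$ up to a power of $2$, and then increase one $X_v$ if necessary. There are $O(Q(\log Q)^{[F:\Q]})$ such families. Applying Proposition \ref{prop:sieve} with only the zero weight, we find that
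\begin{equation}\label{eqn:total}
\sum_{\pi\in\kF_n(Q)}\frac{1}{\kappa(\pi)}\ll Q^{n+1+\delta}.
\end{equation}

Let $y_0$ be the least power of $2$ that is at least $(\log Q)^{1/\delta}$. For each power of $2$ with $y_0\leq y\leq Q^\delta$, define
\[
S_\pi(y)=\sum_{\substack{y<\N\kp\leq2y\\\kp\nmid\kq_\pi}}\frac{y}{\N\kp}\big(|\lambda_\pi(\kp)|^2-1\big).
\]
Let $\kE(Q)$ consist of $\kF_n(Q^{1/2})$ together with those $\pi\in\kF_n(Q)$ for which $|S_\pi(y)|>y^{1-\delta}$ for at least one such $y$.

Fix $y$ and one family $\kF(\kq,X)$. Put $L=c_8Q^{1/2}$, and let $k$ be the largest integer with $(2y)^k\leq L$. Then
\[
1\leq k\leq\log Q\leq y^\delta,\qquad(2y)^k\gg Q^{\frac12-\delta}.
\]
The number $|\lambda_\pi(\kp)|^2-1$ is the character of highest weight $(1,0,\ldots,0,-1)$ evaluated at the Satake parameters. The $j$-th power of this character is a sum of characters whose highest weights have sum zero and entries at most $j$ in absolute value. Hence
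\[
S_\pi(y)^k=\sum_{H(\ba)\leq L}c(\ba)s_\ba(\pi),
\]
with coefficients that are the same for all $\pi\in\kF(\kq,X)$.

Let the $g_\kp$ be independent Haar-distributed $n\times n$ unitary matrices. By orthogonality of characters,
\[
\sum_\ba|c(\ba)|^2=\mathbb{E}\Big(\sum_{\substack{y<\N\kp\leq2y\\\kp\nmid\kq}}\frac{y}{\N\kp}\big(|\mathrm{tr}\,g_\kp|^2-1\big)\Big)^{2k}\leq(A_5ky)^k.
\]
The last bound follows from Hoeffding's inequality, since there are $O(y)$ independent summands, each of mean zero and bounded by $n^2$. Proposition \ref{prop:sieve} now gives
\[
\sum_{\substack{\pi\in\kF(\kq,X)\\|S_\pi(y)|>y^{1-\delta}}}\frac{1}{\kappa(\pi)}\ll Q^{n+\delta}(A_5y^{-1+3\delta})^k\leq Q^{n+\delta}(2y)^{-k(1-4\delta)}\ll Q^{n-\frac12+4\delta}.
\]
We sum over $y$ and over the families, and we bound the contribution of $\kF_n(Q^{1/2})$ by \eqref{eqn:total} with $Q^{1/2}$ in place of $Q$. This yields
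\[
\sum_{\pi\in\kE(Q)}\frac{1}{\kappa(\pi)}\ll Q^{n+\frac12+5\delta}.
\]
Since $\kappa(\pi)\ll Q^\delta$ by \eqref{eqn:kappa}, the bound \eqref{eqn:exceptional} follows.

\subsection{The remaining representations}

Let $\pi\in\kF_n(Q)\setminus\kE(Q)$, and let $z_1<z_2$ be powers of $2$ in $[y_0,Q^\delta]$. The errors $S_\pi(y)/y$ contribute $O(y_0^{-\delta})$ in total. The primes dividing $\kq_\pi$ with norm exceeding $y_0$ have reciprocal sum $O((\log Q)/y_0)$. By Mertens's theorem for $F$ and nonnegativity at the ramified primes,
\begin{equation}\label{eqn:typical}
\sum_{z_1<\N\kp\leq z_2}\frac{\lambda_{\pp}(\kp)}{\N\kp}\geq\log\frac{\log z_2}{\log z_1}-o(1),
\end{equation}
uniformly as $Q\to\infty$.

Let $z$ be the largest power of $2$ not exceeding $Q^{\delta/2}$. Then $\theta_\pi(z)\geq\frac12$ by \eqref{eqn:typical}, and $(\log Q)/\log z\leq4/\delta$. In the notation of Section 4, Theorem \ref{thm:small} gives
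\begin{equation}\label{eqn:conclusion}
\kappa(\pi)\gg\frac{\cM}{\log Q},\qquad1-\beta_1\gg\frac{1}{\log Q},
\end{equation}
the second bound applying if $\beta_1$ exists. Since $C(\pi)>Q^{1/2}$, we have $1-\beta_1\gg1/\log C(\pi)$. As $\beta_1$ is the only possible zero in \eqref{eqn:ZFR}, part (1) follows upon decreasing the constant there.

For $\N\kp\leq Q$, we have
\[
0\leq\N\kp^{-1}-\N\kp^{-\sigma_0}\leq\frac{e\log\N\kp}{\cL\,\N\kp^{\sigma_0}}.
\]
Thus \eqref{eqn:mertens} and \eqref{eqn:typical} give
\begin{align*}
\log\cM\geq\sum_{y_0<\N\kp\leq z^2}\frac{\lambda_{\pp}(\kp)}{\N\kp^{\sigma_0}}&\geq\sum_{y_0<\N\kp\leq z^2}\frac{\lambda_{\pp}(\kp)}{\N\kp}-O(1)\\
&\geq\log\log Q-\log\log\log Q-O(1).
\end{align*}
Together with \eqref{eqn:conclusion}, this proves part (2).

Finally, $C(\pi)$ is large because $C(\pi)>Q^{1/2}$, so \eqref{eqn:HT} applies with $c_4=c'$ and $c_5=c''$. If $\beta_1$ exists, then \eqref{eqn:conclusion} and the inequality $\xi\geq x\geq Q^{c_4A^2}$ show that $\xi^{\beta_1-1}\leq e^{-cA^2}$ for some constant $c>0$. This is absorbed by the error term, which proves part (3).\qed

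\end{document}
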